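\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{convention}{Convention}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Synchronous Combings and the Comparison Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is combable if one can choose paths from the identity to all of its elements so that paths to neighboring elements stay uniformly close at equal times. No bound is placed on the lengths of the paths. We show that the fundamental group of every compact $3$-manifold is combable, including the Nil and Sol groups, and that the same holds for all Baumslag--Solitar groups and all Hilbert modular groups. Hence a combable group can have exponential Dehn function, and its comparison map from polynomially bounded to ordinary cohomology need not be surjective. In the other direction, we give an obstruction coming from central extensions. It yields a nilpotent group of class two which is asynchronously combable but has no synchronous combing.
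\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a finitely generated group and $\B$ a bounding class of functions. The cochains on $G$ whose growth is bounded by a member of $\B$ form a subcomplex of the bar complex, and its inclusion induces the \underline{comparison map}
\[
\Phi^*_{\B}:\B H^*(G)\to H^*(G;\C).
\]
When this map is bijective, $G$ is called \underline{$\B$-isocohomological}. A standard way to verify the property is to produce a \underline{combing}: a choice of paths from the identity to the elements of $G$, such that paths to neighboring elements remain a uniformly bounded distance apart at equal times. If they are only required to remain close after reparameterization, the combing is \underline{asynchronous}. Ogle \cite{Og} and Meyer \cite{Me} showed that a combing by paths of polynomially bounded length makes $G$ isocohomological for the class $\cP$ of polynomials. Ji, Ogle and Ramsey \cite{JOR} extended this to asynchronous combings and to other bounding classes, again under a hypothesis on length.

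The definition of a combing does not mention length, and its strength in the absence of such a hypothesis has been poorly understood. In \cite{ECH} the paths are required to be quasi-geodesics. This forces a quadratic bound on the Dehn function, and so excludes the Nil and Sol groups and the Baumslag--Solitar groups $BS(p,q)$ with $|p|\neq|q|$. Without that requirement, a combable group is still of type $FP^\infty$ \cite{Al}, and its Dehn function is at most exponential \cite{Ge,Br1}. The largest Dehn functions of combable groups that we know of in the literature are those of Bridson's cubic examples \cite{Br3}. The Baumslag--Solitar groups \cite{ECH} and all $3$-manifold groups \cite{Br2} have asynchronous combings. To our knowledge, the following questions, the first and third of which belong to the early theory of combings, have remained open.

\begin{itemize}
\item[Q1.] Is the Dehn function of a combable group polynomially bounded?
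\item[Q2.] Is a combable group $\cP$-isocohomological?
\item[Q3.] Does a group with an asynchronous combing have a synchronous one?
\end{itemize}

\medskip
\noindent{\bf\underline{Theorem A}} All three questions have negative answers.
\medskip

The examples are fundamental groups of closed aspherical manifolds.

\begin{itemize}
\item[A1.] The fundamental group of a closed Sol $3$-manifold is combable and has exponential Dehn function.
\item[A2.] There is a combable group $\Z^3\rtimes\Z^2$ with quadratic Dehn function for which $\Phi^3_{\B}$ is not surjective for any class $\B$ of subexponential functions. Surjectivity also fails, in degree two, for the Sol groups $\Z^2\rtimes\Z$ with monodromy in $SL_2(\Z)$.
\item[A3.] There is a torsion-free nilpotent group $\Z^5\rtimes\Z^2$ of class two which is asynchronously combable but not combable.
\end{itemize}

By (A1), the exponential upper bound for Dehn functions of combable groups is attained. The groups in (A2) are the two solvmanifold groups of \cite{JOR}, where the failure of surjectivity is proved; the new point is that they are combable. So the hypothesis on length in the theorem of Ogle and Meyer cannot be removed. In (A3) the nilpotency class is the least possible, since abelian groups are combable.

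The first two examples come from the following result.

\medskip
\noindent{\bf\underline{Theorem B}} The following groups are combable.
\begin{enumerate}
\item The fundamental group of any compact $3$-manifold.
\item $\Z^d\rtimes\Z^k$, whenever $\Z^k$ acts by matrices diagonalizable over $\C$.
\item Any lattice in a Heisenberg group $H^{2m+1}$.
\item Every Baumslag--Solitar group $BS(p,q)$.
\item $SL_2(\cO_K)$, for the ring of integers $\cO_K$ of any number field $K$.
\end{enumerate}
\medskip

Combings are usually built one path at a time, from a normal form. We instead specify the positions of all the paths at a given moment. They form a Lipschitz self-map of the group with bounded image. Because length is unrestricted, time may run as slowly as we please, and the real task is to find such maps which fix larger and larger balls while keeping the Lipschitz constant bounded. For Sol it is enough to truncate coordinates. For Nil we use the flow of a contact vector field. For $BS(p,q)$ we unfold the sheets of the Cayley complex one at a time.

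The same point of view gives the obstruction behind (A3).

\medskip
\noindent{\bf\underline{Theorem C}} Let $\widetilde G$ be a finitely presented group and $c\in\widetilde G$ a central element of infinite order. Suppose that, for some $1\le a<b$, the Dehn function of $\widetilde G$ is $O(n^a)$ and the word length of $c^{2^k}$ is $O(2^{k/b})$. Then $\widetilde G/\langle c\rangle$ is not combable.
\medskip

The closest earlier work is that of Mineyev \cite{Mi}, who proved the vanishing of reduced $\ell^1$-homology for combable groups and for $3$-manifold groups. Theorem C can be read as an application of his first result, although we give a direct proof. Theorem B(1) puts $3$-manifold groups among the combable ones. We do not decide whether $SL_n(\Z)$ is combable for $n\geq3$.

The paper is organized as follows. Section 2 fixes definitions and gives a criterion for combability. In section 3 we treat solvmanifolds and Heisenberg groups, and deduce the statement about $3$-manifolds. Section 4 deals with Baumslag--Solitar and Hilbert modular groups, completing the proof of Theorem B. Theorem C and example (A3) are in section 5. In section 6 we return to the comparison map and finish the proof of Theorem A.

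\section{Preliminaries}

\subsection{Bounding classes}

Following \cite{JOR}, a \underline{bounding class} $\B$ is a set of positive non-decreasing functions on $\R_+$ which contains the constant $1$ and is closed, up to domination, under positive linear combinations and linear changes of variable. Write $|g|$ for word length. A cochain $\omega:G^n\to\C$ is \underline{$\B$-bounded} if
\[
|\omega(g_1,\dots,g_n)|\le f(|g_1|+\dots+|g_n|)
\]
for some $f\in\B$. The cohomology of the complex of these cochains is $\B H^*(G)$. A function $f$ is \underline{subexponential} if $\log f(x)/x\to0$ as $x\to\infty$.

\subsection{Combings}

\begin{definition}
A \underline{combing} of a metric space $Y$ is a sequence of maps $f_n:Y\to Y$, $n\geq0$, satisfying the following for some constant $C$.
\begin{itemize}
\item[(C1)] $f_0$ is constant, and for each $y$ one has $f_n(y)=y$ for all large $n$.
\item[(C2)] $d(f_n(y),f_{n+1}(y))\le C$ for all $n$ and $y$.
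\item[(C3)] $d(f_n(y),f_n(y'))\le C\,d(y,y')+C$ for all $n$, $y$ and $y'$.
\end{itemize}
A finitely generated group is \underline{combable} if it has a combing in a word metric.
\end{definition}

The path to $y$ is $n\mapsto f_n(y)$. In a group, subdividing time turns these into edge paths, possibly with pauses, and one recovers the definition used in \cite{Al,Ge,Br3}. Our paths run from the basepoint outward, as is customary; those in \cite{JOR} run the other way. Automatic groups are combable \cite{ECH}.

Note that each $f_n$ has bounded image, by (C1) and (C2). In a geodesic space, (C3) need only be checked for $d(y,y')\le1$.

\begin{convention}
The letter $C$ denotes a constant which may change from line to line. In sections 3 and 4 it depends only on the space under consideration, and never on points, times or stages of a construction.
\end{convention}

We record two standard facts.

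\begin{lemma}\label{lem:perm}
Combability is a quasi-isometry invariant. A free product of two combable groups is combable.
\end{lemma}

\begin{proof}
Let $\iota:Y'\to Y$ be a quasi-isometry with quasi-inverse $\iota'$, and let $(f_n)$ be a combing of $Y$. The maps $\iota' f_n\iota$ satisfy (C2) and (C3), and the first is constant. The path of $y'$ eventually stops at $\iota'\iota(y')$, a bounded distance from $y'$. Replacing this final value by $y'$, from some time $n\geq1$ on, gives a combing of $Y'$.

For a free product, arrange that the paths in both factors start at the identity. Given a normal form $g_1\cdots g_r$, follow the path of $g_1$ until it stops for good, then the translate by $g_1$ of the path of $g_2$, and so on. Multiplication by a generator on the right changes, creates or deletes only the last syllable. So the paths to neighboring elements agree until the last syllable begins. From then on they stay close, by (C3) in one of the factors.
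\end{proof}

\subsection{Slowing down time}

\begin{lemma}\label{lem:slow}
Let $Y$ be a geodesic space and $F_t:Y\to Y$, $t\geq0$, a family of maps. Suppose there is a constant $C$ such that
\begin{enumerate}
\item $F_0$ has bounded image, and each $y$ is fixed by $F_t$ for all large $t$;
\item for every $T$ there is $\eta>0$ with $d(F_t(y),F_{t'}(y))\le C$ for all $y$, whenever $t,t'\le T$ and $|t-t'|\le\eta$;
\item $d(F_t(y),F_t(y'))\le C$ for all $t$, whenever $d(y,y')\le1$.
\end{enumerate}
Then $Y$ has a combing.
\end{lemma}

\begin{proof}
By (2), there is a sequence $0=t_1<t_2<\cdots$ tending to infinity such that $F_{t_n}$ and $F_{t_{n+1}}$ are within $C$ of each other. Put $f_n=F_{t_n}$ for $n\geq1$, and let $f_0$ be constant.
\end{proof}

For $x\in\R$ and $t\in\R$ we write
\[
[x]_t=\max\{-e^t,\min\{x,e^t\}\}.
\]
This truncation will be used through the inequality
\begin{equation}\label{eq:trunc}
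\bigl|[x]_t-[x']_t\bigr|\le\min\{|x-x'|,\,2e^t\}.
\end{equation}

\section{Solvmanifolds, nilmanifolds and $3$-manifold groups}

\subsection{Solvmanifolds}

Given linear forms $\alpha_1,\dots,\alpha_d$ on $\R^k$, let $Y$ be $\R^d\times\R^k$, with coordinates $(x,a)$ and Riemannian metric
\begin{equation}\label{eq:metric}
\sum_{i=1}^d e^{-2\alpha_i(a)}dx_i^2+|da|^2 .
\end{equation}
The case $d=2$, $k=1$, $\alpha_1=-\alpha_2\neq0$ is Sol. We first need a suitable retraction of $\R^k$.

\begin{lemma}\label{lem:fan}
There are maps $r_t:\R^k\to\R^k$, $t\geq0$, such that $r_t(a)$ is Lipschitz in $(t,a)$, $|r_t(a)|\le Ct$, $r_t(a)=a$ for $t\geq C|a|$, and
\begin{equation}\label{eq:fan}
\alpha_i(r_t(a))\geq\min\{\alpha_i(a),t\}\qquad\text{for all }i.
\end{equation}
\end{lemma}

\begin{proof}
Choose a finite simplicial fan covering $\R^k$ such that no $\alpha_i$ changes sign on any of its cones. Choose generators $u_j$ of its rays, long enough that every nonzero value $|\alpha_i(u_j)|$ is at least $1$. Each $a$ is uniquely a sum $\sum_j c_j(a)u_j$ with $c_j(a)\geq0$, where the $u_j$ that occur span a cone of the fan. The functions $c_j$ are continuous and piecewise linear. Put
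\[
r_t(a)=\sum_j\min\{c_j(a),t\}\,u_j .
\]
Only (\ref{eq:fan}) needs proof. Fix $i$ and a cone containing $a$. If $\alpha_i\le0$ on the cone, then $\alpha_i(r_t(a))\geq\alpha_i(a)$. Suppose $\alpha_i\geq0$ on the cone. If $c_j(a)>t$ for some $j$ with $\alpha_i(u_j)>0$, then $\alpha_i(r_t(a))\geq t$. Otherwise $\alpha_i(r_t(a))=\alpha_i(a)$.
\end{proof}

\begin{theorem}\label{thm:sol}
The space $Y$ has a combing. Consequently $\Z^d\rtimes\Z^k$ is combable whenever $\Z^k$ acts by matrices diagonalizable over $\C$.
\end{theorem}

\begin{proof}
Define
\[
F_t(x,a)=\bigl([x_1]_t,\dots,[x_d]_t,\;r_t(a)\bigr).
\]
Condition (1) of Lemma \ref{lem:slow} is clear. For $t\le T$ all values lie in one compact set, on which (\ref{eq:metric}) is comparable to the Euclidean metric. In the Euclidean metric $F_t(x,a)$ is Lipschitz in $t\in[0,T]$, uniformly in $(x,a)$. This gives (2).

For (3), let $(x,a)$ and $(x',a')$ be at distance at most $1$. Then $|a-a'|\le1$ and $|x_i-x_i'|\le Ce^{\alpha_i(a)}$. By (\ref{eq:trunc}) and (\ref{eq:fan}),
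\[
\bigl|[x_i]_t-[x_i']_t\bigr|\le Ce^{\min\{\alpha_i(a),t\}}\le Ce^{\alpha_i(r_t(a))}.
\]
So the two images are joined by a path of length at most $C$: change $x$ at the level $r_t(a)$, and then move from $r_t(a)$ to $r_t(a')$.

Now let $\Z^k$ act on $\Z^d$ by diagonalizable matrices. Since they commute, $\R^d$ splits into invariant lines and planes, on each of which $m\in\Z^k$ acts as a Euclidean similarity whose ratio is the exponential of a linear form in $m$. Take orthonormal coordinates on these summands, and list the linear forms with multiplicity as $\alpha_1,\dots,\alpha_d$. Then
\begin{equation}\label{eq:action}
(v,m)\cdot(x,a)=(v+m\cdot x,\;m+a)
\end{equation}
is a free, proper, cocompact isometric action of $\Z^d\rtimes\Z^k$ on $Y$. Lemma \ref{lem:perm} applies.
\end{proof}

\subsection{Heisenberg groups}

Write $H=H^{2m+1}=\R^m\times\R^m\times\R$, with coordinates $(x,y,z)$ and left-invariant contact form
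\[
\theta=dz+\tfrac12\sum_i(x_i\,dy_i-y_i\,dx_i).
\]
The horizontal distribution $\ker\theta$ has the orthonormal frame
\[
X_i=\partial_{x_i}+\tfrac12y_i\partial_z,\qquad Y_i=\partial_{y_i}-\tfrac12x_i\partial_z .
\]
So the length of a horizontal vector is the Euclidean length of its $(x,y)$-component. Give $H$ the resulting Carnot--Carath\'eodory metric. It is geodesic, induces the usual topology, and is quasi-isometric to any lattice in $H$. The dilation $\delta_t(x,y,z)=(e^tx,e^ty,e^{2t}z)$ multiplies distances by $e^t$. Let $E$ be the vector field generating $\delta_t$, and put
\[
\lambda=\tfrac14\log\bigl((|x|^2+|y|^2)^2+z^2\bigr),\qquad\lambda(0)=-\infty .
\]
Then $\lambda$ is smooth away from $0$, its sublevel sets are compact, and $\lambda\circ\delta_t=\lambda+t$.

Truncating coordinates destroys horizontality, so we cut off the Hamiltonian of $E$ instead. The use of contact flows to produce maps of $H$ with controlled distortion goes back to Kor\'anyi and Reimann \cite{KR}. For a smooth function $K$, set
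\[
W_K=K\partial_z+\sum_i\bigl((X_iK)Y_i-(Y_iK)X_i\bigr).
\]
One has $\theta(W_K)=K$, and $d\theta(W_K,w)=-dK(w)$ for horizontal $w$. Hence the Lie derivative of $\theta$ along $W_K$ vanishes on horizontal vectors, and the flow of $W_K$ preserves $\ker\theta$. Also $W_{2z}=E$.

\begin{lemma}\label{lem:flow}
There are $L>0$ and a compactly supported smooth vector field $W$ on $H$, equal to $E$ on $\{\lambda\le0\}$, whose flow $\varphi_t$ preserves both $\ker\theta$ and $\{\lambda\le L\}$, and satisfies
\[
|D\varphi_t(w)|\le e^{t+L}|w|
\]
for all $t\geq0$ and all horizontal $w$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. For $L$ large there is a smooth non-increasing $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[L,\infty)$, with $|\chi'|,|\chi''|\le\varepsilon$. Take $W=W_K$ for $K=2z\,\chi(\lambda)$. Then
\[
W=\chi(\lambda)E+\chi'(\lambda)V,\qquad V=2z\sum_i\bigl((X_i\lambda)Y_i-(Y_i\lambda)X_i\bigr).
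\]
Since $E\lambda=1$ and $V\lambda=0$, along every nonzero orbit we have
\begin{equation}\label{eq:ode}
\frac{d\lambda}{dt}=\chi(\lambda).
\end{equation}
In particular $\{\lambda\le L\}$ is invariant.

The $(x,y)$-component of $W$ is $\chi(\lambda)(x,y)+\chi'(\lambda)\nu$, where $\nu:H\setminus\{0\}\to\R^{2m}$ is smooth, independent of $\chi$, and homogeneous of degree one under dilations. Its derivative along a horizontal vector $w$, with $(x,y)$-component $\bar w$, is
\[
\chi\,\bar w+\chi'\,(w\lambda)\,(x,y)+\chi''\,(w\lambda)\,\nu+\chi'\,w\nu .
\]
The functions $X_i\lambda$ and $Y_i\lambda$ are homogeneous of degree $-1$. By homogeneity and the compactness of $\{\lambda=0\}$, the last three terms have total length at most $M\varepsilon|w|$, where $M$ depends only on $m$. They vanish where $\lambda\le0$. Fix $\varepsilon=1/(2M)$.

The displayed expression is the rate of change of $\bar w$ under the linearized flow. Therefore $\frac{d}{dt}\log|D\varphi_t(w)|$ equals $1$ while the orbit is in $\{\lambda\le0\}$, and is at most $\chi(\lambda)+\frac12$ elsewhere. It can exceed $1$ only while $0<\lambda<L$ and $\chi(\lambda)>\frac12$, and then by at most $\frac12$. By (\ref{eq:ode}), an orbit spends time at most $2L$ in that region. Integrating gives the estimate.
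\end{proof}

\begin{theorem}\label{thm:nil}
Every lattice in $H^{2m+1}$ is combable.
\end{theorem}

\begin{proof}
For $q\in H$ define
\[
F(q)=\varphi_t(\delta_{-t}q),\qquad\text{for any }t\geq\max\{\lambda(q),0\}.
\]
This does not depend on $t$, because $W=E$ on $\{\lambda\le0\}$. The map $F$ is smooth and preserves $\ker\theta$. It is the identity on $\{\lambda\le0\}$, its image lies in the compact set $\{\lambda\le L\}$, and $F\delta_t=\varphi_tF$ for all $t$. By Lemma \ref{lem:flow} it stretches horizontal vectors by at most $e^{t+L}e^{-t}=e^L$, so it is $e^L$-Lipschitz.

Put $F_t=\delta_tF\delta_{-t}$. This map is also $e^L$-Lipschitz, has bounded image, and fixes $\{\lambda\le t\}$. So conditions (1) and (3) of Lemma \ref{lem:slow} hold. Moreover $F_t=\delta_t\varphi_{-t}F$, and $(t,p)\mapsto\delta_t\varphi_{-t}(p)$ is uniformly continuous on $[0,T]\times\{\lambda\le L\}$. This gives (2). Thus $H$ has a combing, and so do its lattices.
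\end{proof}

\subsection{$3$-manifold groups}

\begin{theorem}\label{thm:three}
The fundamental group of a compact $3$-manifold $M$ is combable.
\end{theorem}

\begin{proof}
Passing to a double cover, we may assume $M$ is orientable. Then $\pi_1(M)$ is the free product of the fundamental groups of the prime summands of $M$. By \cite[Theorem 12.4.7]{ECH} and Perelman's geometrization theorem, the group of a prime summand is automatic unless that summand is a closed manifold modeled on Nil or Sol. In the Nil case the group is virtually a lattice in $H^3$. In the Sol case it is virtually $\Z^2\rtimes\Z$ with hyperbolic monodromy. Apply Theorems \ref{thm:sol} and \ref{thm:nil} and Lemma \ref{lem:perm}.
\end{proof}

\section{Baumslag--Solitar and Hilbert modular groups}

\subsection{Baumslag--Solitar groups}

Let $BS(p,q)=\langle g,h\mid hg^ph^{-1}=g^q\rangle$, with $p,q\neq0$. If $|p|=|q|$, the group is virtually the product of $\Z$ and a free group, hence automatic. So assume $|p|\neq|q|$, and put $\kappa=\bigl|\log|q/p|\bigr|$.

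We use the standard model space (see \cite{Wh}). The group acts on $\R$ by $g(x)=x+1$ and $h(x)=(q/p)x$. Let $T$ be the Bass--Serre tree, with edges of length $\kappa$. The \underline{height} $\beta$ of the vertex $\gamma\langle g\rangle$ is the logarithm of the factor by which $\gamma$ expands $\R$. Extend $\beta$ linearly over edges, so that it has slope $\pm1$. An \underline{upward ray} is a ray along which $\beta$ increases; every vertex is the origin of one. The group acts properly and cocompactly by isometries on $Y=T\times\R$, with length element $|d\tau|+e^{-\beta(\tau)}|dx|$. We have
\begin{equation}\label{eq:bs}
d\bigl((\tau,x),(\tau',x')\bigr)\le d_T(\tau,\tau')+e^{-\beta(\tau)}|x-x'| .
\end{equation}
Call $(\tau,x)$ and $(\tau',x')$ \underline{close} if $d_T(\tau,\tau')\le1$ and $|x-x'|\le3e^{\beta(\tau)}$. Points at distance at most $1$ are close.

The new difficulty is that a tree cannot be truncated gradually while keeping heights fixed. The next lemma lets us pass from one sheet to another along a moving front.

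\begin{lemma}\label{lem:sweep}
Let $S\subset T$ be a subtree, $w\in S$ a vertex, and $\ell\subset S$ an upward ray from $w$. Let $\ell'$ be an upward ray meeting $S$ only in its origin $w$. Put $S'=S\cup\ell'$, and let $\pi:S'\to S$ fix $S$ and fold $\ell'$ isometrically onto $\ell$. There are maps $\sigma_s:S'\times\R\to S'\times\R$, $s\in\R$, fixing $S\times\R$ pointwise, such that:
\begin{enumerate}
\item $d(\sigma_s(P),\sigma_{s'}(P'))\le C$ whenever $P,P'$ are close and $|s-s'|\le1$, for an absolute constant $C$;
\item on any given compact set, $\sigma_s=\pi\times\id$ for $s\ll0$, and $\sigma_s=\id$ for $s\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Shifting $\beta$ and rescaling $x$, we may assume $\beta(w)=0$. Describe a point of $\ell'\times\R$ by $(u,x)$, where $u\geq0$ is its height. Put
\[
v=\log\max\{|x-s|,\,e^u\}\geq u .
\]
The image of this point under $\sigma_s$ lies over $\ell'$ if $x\le s$, and over $\ell$ if $x>s$. Its height $u_*$ and horizontal coordinate $x_*$ are
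\[
(u_*,x_*)=
\begin{cases}
(2(v-u),\;s)& \text{if } v<2u,\\
(4u-v,\;x)& \text{if } 2u\le v\le3u,\\
(u,\;x)& \text{if } v\geq3u.
\end{cases}
\]
The line $u=0$ is fixed, so we may extend $\sigma_s$ by the identity. Statement (2) follows from the last case. Note that $u_*$ is a continuous piecewise linear function of $(u,v)$, and that $u_*\le\min\{2u,2(v-u)\}$.

For (1), suppose first that $P=(u,x)$ and $P'=(u',x')$ both lie over $\ell'$. Use primes for the quantities attached to $P'$ and $s'$. Then $|u-u'|\le1$ and
\begin{equation}\label{eq:front}
|(x-s)-(x'-s')|\le4e^u .
\end{equation}
It follows that $|v-v'|\le C$, and hence $|u_*-u_*'|\le C$. If the two images lie over different rays, then (\ref{eq:front}) gives $|x-s|\le4e^u$. In that case $v-u\le C$, so $u_*,u_*'\le C$. Either way the images have tree coordinates at distance at most $C$.

By (\ref{eq:bs}) it remains to show $|x_*-x_*'|\le Ce^{u_*}$. There are three cases.
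\begin{itemize}
\item If $v\geq2u$ and $v'\geq2u'$, then $|x_*-x_*'|=|x-x'|\le3e^u$ and $u\le u_*$.
\item If $v<2u$ and $v'<2u'$, then $|x_*-x_*'|=|s-s'|\le1\le e^{u_*}$.
\item Otherwise, say $v\geq2u$ and $v'<2u'$. Then $v\le2u+C$, so $u_*\geq4u-v\geq v-C$. Hence $|x_*-x_*'|=|x-s'|\le e^v+1\le Ce^{u_*}$. The opposite case is the same, since $|u_*-u_*'|\le C$.
\end{itemize}

Finally suppose that one of the two points does not lie over $\ell'$, and so is fixed. If the other lies over $\ell'$, its height satisfies $u\le1$. It is then moved a bounded distance, because $u_*\le2u$ and $|x_*-x|\le e^{2u}$. This proves (1).
\end{proof}

\begin{theorem}\label{thm:bs}
Every Baumslag--Solitar group is combable.
\end{theorem}

\begin{proof}
We exhaust $T$ by subtrees $T_0\subset T_1\subset\cdots$. Let $T_0$ be an upward ray from a vertex $o$, and enumerate the edges of $T$. Given $T_k$, take the first edge which meets $T_k$ but is not contained in it, and let $w_k$ be its endpoint in $T_k$. If the edge descends from $w_k$, adjoin it. If it ascends, extend it to an upward ray and adjoin that ray. Then $\bigcup T_k=T$, and by induction every vertex of $T_k$ is the origin of an upward ray in $T_k$.

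Define a retraction $\pi_k:T_{k+1}\to T_k$ as follows. In the first case, collapse the new edge to $w_k$. In the second, fold the new ray onto an upward ray of $T_k$ from $w_k$. Each $\pi_k$ is $1$-Lipschitz and does not lower heights. The same is therefore true of the retraction $\rho_k:T\to T_k$ which equals $\pi_k\cdots\pi_{j-1}$ on $T_j$ for $j>k$. Note that $\rho_k=\pi_k\rho_{k+1}$.

Choose an increasing sequence $t_k\to\infty$, with $t_k$ larger than the heights of $o,w_0,\dots,w_{k-1}$. For $t\geq t_k$, the part of $T_k$ at height at most $t$ is a compact subtree, and the rest consists of finitely many disjoint upward rays. Let $\tau\mapsto\tau^t$ be the retraction of $T_k$ onto this subtree, so that $\beta(\tau^t)=\min\{\beta(\tau),t\}$. Set
\[
F_{k,t}(\tau,x)=\bigl(\rho_k(\tau)^t,\;[x]_t\bigr).
\]
The height of $\rho_k(\tau)^t$ is at least $\min\{\beta(\tau),t\}$. So by (\ref{eq:trunc}), $F_{k,t}$ sends close points to close points. For $t\in[t_k,t_{k+1}]$ its values lie in a compact set, and it varies continuously with $t$ in the uniform distance. For $t=t_{k+1}$ we have
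\[
F_{k,t}=(\pi_k\times\id)\circ F_{k+1,t}.
\]

We now list the maps of the combing. Begin with a constant map, followed by $F_{0,t_0}$. Having reached $F_{k,t_k}$, increase $t$ to $t_{k+1}$ in finitely many steps, each moving all points by at most $1$. Then pass from $F_{k,t}$ to $F_{k+1,t}$, where $t=t_{k+1}$. If $T_{k+1}$ was obtained by adjoining an edge, these two maps are within $\kappa$ of each other, and we do so in one step. If it was obtained by adjoining a ray, apply Lemma \ref{lem:sweep} with $S=T_k$ and run through
\[
\sigma_s\circ F_{k+1,t},\qquad s=-N,-N+1,\dots,N .
\]
The image of $F_{k+1,t}$ is relatively compact. So for $N$ large, this list begins with $F_{k,t}$ and ends with $F_{k+1,t}$.

Conditions (C2) and (C3) follow from the properties of $F_{k,t}$ and Lemma \ref{lem:sweep}(1). If $\tau\in T_k$, $\beta(\tau)\le t_k$ and $|x|\le e^{t_k}$, then every map from $F_{k,t_k}$ onward fixes $(\tau,x)$. This is (C1).
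\end{proof}

\subsection{Hilbert modular groups}

Let $K$ be a number field. The group $\Gamma=SL_2(\cO_K)$ acts properly on a product $X=\prod_iX_i$, with one hyperbolic plane for each real place of $K$ and one hyperbolic $3$-space for each complex place. Put $m_i=1$ or $2$ accordingly.

Reduction theory \cite{Bo} provides a $\Gamma$-invariant family of pairwise disjoint open horoballs whose complement $X_0$ is connected and cocompact. Each horoball has the form
\[
U=\Bigl\{P\in X\ :\ \sum_im_i\log y_i(P_i)>0\Bigr\},
\]
where $y_i$ is the height in suitable upper half-space coordinates on $X_i$. With its path metric, $X_0$ is quasi-isometric to $\Gamma$. By cocompactness, a bound on the $X$-distance between two points of $X_0$ gives a bound on their $X_0$-distance. So it suffices to estimate distances in $X$.

\begin{theorem}\label{thm:hilbert}
The group $SL_2(\cO_K)$ is combable.
\end{theorem}

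\begin{proof}
Fix a point in each $X_i$. For $P\in X_0$ and $t\geq0$, let $Q_i$ be the nearest point to $P_i$ in the closed ball of radius $t$ about it, and put $\Delta_i=d(P_i,Q_i)$. If $Q=(Q_i)$ lies in $X_0$, set $F_t(P)=Q$.

Otherwise $Q$ lies in a unique horoball $U$, at depth $s=\sum_im_i\log y_i(Q_i)>0$. Since $P\notin U$ and each $\log y_i$ is $1$-Lipschitz, $s\le\sum_im_i\Delta_i$. Put
\[
s_i=\frac{s\,\Delta_i}{\sum_jm_j\Delta_j}\le\Delta_i ,
\]
and obtain $F_t(P)$ from $Q$ by multiplying the $i$th height coordinate by $e^{-s_i}$, for each $i$. As $\sum m_is_i=s$, this point lies in $\partial U\subset X_0$. Observe that $s_i$ is a Lipschitz function of $(s,(\Delta_j)_j)$ on the convex cone where $\Delta_j\geq0$ and $0\le s\le\sum m_j\Delta_j$. Observe also that multiplying the height by $e^{-s_i}$ is an $e^{s_i}$-Lipschitz map of $X_i$.

We check the conditions of Lemma \ref{lem:slow}. For $t\le T$ the points $Q$ lie in a compact set, so their depths are at most some $D=D(T)$. Condition (1) follows.

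For (3), let $d(P,P')\le1$. In hyperbolic space, projection to a convex set contracts lengths by the factor $1/\cosh\Delta$ at distance $\Delta$ from the set. Hence
\[
d(Q_i,Q_i')\le Ce^{-\Delta_i}.
\]
If $Q$ and $Q'$ lie in the same horoball, then $|s_i-s_i'|\le C$, and the $i$th coordinates of the images are at distance at most
\[
e^{s_i}d(Q_i,Q_i')+|s_i-s_i'|\le C .
\]
If not, the segment from $Q$ to $Q'$ meets $X_0$. Then each of $Q,Q'$ is in $X_0$ or has depth at most $C$, and is moved at most $C$. This proves (3).

Changing $t\le T$ by at most $\eta$ changes each $Q_i$ and $\Delta_i$ by at most $\eta$. The same two cases show that $F_t(P)$ moves by at most $Ce^{D}\eta$. This proves (2).
\end{proof}

Theorems \ref{thm:sol} through \ref{thm:hilbert} together give Theorem B.

\section{Central extensions and groups without combings}

\subsection{An obstruction}

\begin{proof}[Proof of Theorem C]
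Fix a finite presentation of $\widetilde G$. Let $\Lambda$ be the Cayley graph of $G=\widetilde G/\langle c\rangle$ with respect to the images of its generators, with edges labeled by those generators. A closed edge path $\gamma$ in $\Lambda$ spells a word whose value in $\widetilde G$ is a power $c^{\omega(\gamma)}$. A choice of lifts to $\widetilde G$ of the elements of $G$ extends $\omega$ to an integer-valued $1$-cochain on $\Lambda$. Since there are finitely many words of each length, $\omega$ is bounded on closed paths of bounded length.

Suppose $(f_n)$ is a combing of $G$. Extend each $f_n$ over $\Lambda$ by sending every edge to a geodesic path, except that an edge whose endpoints are both fixed is sent to itself. Let $\omega_n=f_n^*\omega$. By (C3), the image under $f_n$ of a loop labeled by a relator of $\widetilde G$ has length bounded independently of $n$ and of the position of the loop. So there is $M$ such that $|\omega_n|\le M$ on all these loops, for all $n$. A word $w$ which is trivial in $\widetilde G$ is, as a $1$-chain in $\Lambda$, a signed sum of $\operatorname{Area}(w)$ such loops. Therefore
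\begin{equation}\label{eq:area}
|\omega_n(w)|\le M\operatorname{Area}(w).
\end{equation}

Let $w_k$ be a shortest word for $c^{2^k}$, viewed as a loop at the identity of $\Lambda$, and put
\[
\mu_n(k)=2^{-k}\omega_n(w_k).
\]
The word $w_{k+1}w_k^{-2}$ is trivial in $\widetilde G$ and has length $O(2^{k/b})$, so its area is $O(2^{ka/b})$. By (\ref{eq:area}),
\begin{equation}\label{eq:step}
|\mu_n(k+1)-\mu_n(k)|\le C\,2^{-k(1-a/b)},
\end{equation}
with $C$ independent of $n$ and $k$.

For fixed $n$ the map $f_n$ has finite image, so $\omega_n$ is bounded on edges. Hence $\omega_n(w_k)=O(2^{k/b})$, and $\mu_n(k)\to0$ as $k\to\infty$. Summing (\ref{eq:step}) from $k$ to infinity gives
\[
|\mu_n(k)|\le C\,2^{-k(1-a/b)}\qquad\text{for all }n\text{ and }k .
\]
Choose $k$ so that the right side is less than $1$. By (C1), some $f_n$ fixes every vertex of $w_k$. For this $n$ we have $\mu_n(k)=2^{-k}\omega(w_k)=1$, a contradiction.
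\end{proof}

\noindent{\bf\underline{Remark}} In the Cayley $2$-complex of $G$, let $D$ be a $2$-chain filling $w_0$, and let $E_k$ be a least-area filling of $w_{k+1}-2w_k$ by relators of $\widetilde G$. Then $D+\sum_{k\geq0}2^{-k-1}E_k$ is a summable $2$-cycle on which the bounded cocycle $\delta\omega$ takes the value $1$. Thus $G$ has nonzero reduced $\ell^1$-homology in degree two. This is the link with \cite{Mi}.

\subsection{A nilmanifold}

Let $\Pi$ be the additive group of real polynomials in $x,y$ of degree at most two which take integer values on $\Z^2$. It is free abelian on
\[
1,\quad x,\quad y,\quad\binom x2,\quad xy,\quad\binom y2 .
\]
Let $\Z^2$ act on $\Pi$ by translating the variables, and put $\widetilde N=\Pi\rtimes\Z^2$. This is a lattice in the jet group $J^2(\R^2)$. By a theorem of Young \cite{Yo}, lattices in the jet groups $J^m(\R^2)$ have quadratic Dehn function. The constant polynomial $c=1$ is central in $\widetilde N$, and we set
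\[
N=\widetilde N/\langle c\rangle\cong\Z^5\rtimes\Z^2 .
\]

\begin{corollary}\label{cor:N}
The group $N$ is torsion-free and nilpotent of class two. It is asynchronously combable but not combable.
\end{corollary}

\begin{proof}
The commutator subgroup of $N$ is spanned by the classes of $x$ and $y$, which are central. Bridson \cite{Br2} proved that a semidirect product $\Z^d\rtimes Q$ is asynchronously combable whenever $Q$ is. So $N$ is asynchronously combable.

Taking a commutator with a translation takes a finite difference of a polynomial. Start with $n_1xy$, take the difference with step $n_2$ in $y$, and then with step $n_3$ in $x$. The result is the constant $n_1n_2n_3$. Thus $c^{n_1n_2n_3}$ has word length $O(n_1+n_2+n_3)$. Writing $2^k$ as a product of three powers of two, each at most $2^{k/3+1}$, shows that $c^{2^k}$ has length $O(2^{k/3})$. Theorem C applies with $a=2$ and $b=3$.
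\end{proof}

\section{The comparison map for combable groups}

The following argument is due in substance to Gromov. The two cases we need appear in \cite[Section 6.4]{JOR}; we include the short proof for completeness.

\begin{proposition}\label{prop:comp}
Let $G=\Z^d\rtimes\Z^k$, where $\Z^k$ acts by diagonalizable matrices in $SL_d(\Z)$, one of which has no eigenvalue of absolute value one. Then $\Phi^d_{\B}$ is not surjective for any bounding class $\B$ consisting of subexponential functions.
\end{proposition}

\begin{proof}
The group $G$ acts freely on the contractible space $Y$ by (\ref{eq:action}) and preserves the closed form $dx_1\wedge\dots\wedge dx_d$. A suitable multiple of this form defines a class $\xi\in H^d(G;\C)$ which takes the value $1$ on the fundamental class of $\Z^d$.

By hypothesis there is $m\in\Z^k$ with $\alpha_i(m)\neq0$ for all $i$. After traveling a distance $O(\log n)$ in the direction $\pm m$, one can change $x_i$ by $O(n)$ along a path of bounded length. So for a basis $e_1,\dots,e_d$ of $\Z^d$, the elements $ne_j$ have word length $O(\log n)$ in $G$. The bar cycle
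\[
\sum_{\sigma\in S_d}\operatorname{sgn}(\sigma)\,[\,ne_{\sigma(1)}\,|\cdots|\,ne_{\sigma(d)}\,]
\]
represents $n^d$ times the fundamental class of $\Z^d$. Any cocycle representing $\xi$ therefore has absolute value at least $n^d/d!$ on some tuple of total length $O(\log n)$. It cannot be $\B$-bounded.
\end{proof}

\begin{proof}[Proof of Theorem A]
The fundamental group of a closed Sol $3$-manifold has exponential Dehn function \cite[Chapter 8]{ECH}, and it is combable by Theorem \ref{thm:three}. This is (A1), which answers Q1. Theorem \ref{thm:bs} gives further examples, namely $BS(p,q)$ with $|p|\neq|q|$.

For (A2), let $K$ be a totally real cubic field, and let $\Z^2$ be its group of totally positive units, acting on $\cO_K\cong\Z^3$ by multiplication. The group $\Z^3\rtimes\Z^2$ has quadratic Dehn function \cite{Dr}. The action is diagonalizable with determinant one, and no unit other than $\pm1$ has a conjugate of absolute value one. So the group is combable by Theorem \ref{thm:sol}, and Proposition \ref{prop:comp} applies to it. The same two results apply to $\Z^2\rtimes\Z$ with hyperbolic monodromy in $SL_2(\Z)$. This answers Q2.

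Finally, (A3) is Corollary \ref{cor:N}, which answers Q3.
\end{proof}

\end{document}
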